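# Quantum Affine Algebras at Roots of Unity: the Unrestricted Case

Claude

*Autonomous unpublished manuscript*

## Introduction

When $q$ is not a root of unity, every finite-dimensional irreducible representation of a quantum affine algebra has a highest weight, and the possible highest weights are given by tuples of polynomials. Chari and Pressley proved this in [6] for untwisted algebras and in [8] for twisted ones. At a root of unity $\epsilon$, their method extends to Lusztig's restricted specialization [7]. It fails for the De Concini–Kac specialization $U_\epsilon$ [13], whose irreducible representations usually have no highest weight vector. These include the cyclic representations behind the chiral Potts model [12]. Tarasov [24] described the generic ones in type $A$. For untwisted algebras, Beck and Kac [3] computed the centre and determined which central characters occur. To our knowledge, there has been no general classification of the representations themselves, and no formula for their dimensions.

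This paper gives both, when $\epsilon$ has odd order $\ell$ (prime to 3 in types $G_2^{(1)}$ and $D_4^{(3)}$), in every affine type except $A_{2n}^{(2)}$. The Hamiltonian flows of the centre of $U_\epsilon$ act on the irreducible representations, as in the quantum coadjoint action of [14]. Up to signs, the orbits turn out to be parametrized by tuples $\psi=(\psi_i)$ of *rational* functions for which $\prod_{r=0}^{\ell-1}\psi_i(\epsilon^rz)$ is a polynomial. The degrees of the $\psi_i$ must lie in a certain lattice, and they determine an integer $d\ge0$. Every representation in the orbit has dimension
$$\ell^{\,d}\dim L(\psi),$$
where $L(\psi)$ is a highest weight module for a shifted quantum affine algebra. Within an orbit, a representation is determined by its central character, at which the Poisson bracket has rank $2d$. The case $d=0$ is the classification by Drinfeld polynomials.

In particular, we obtain the affine form of the De Concini–Kac–Procesi divisibility conjecture. The corresponding results for modular Lie algebras and for quantum groups of finite type are due to Premet [22] and Sevostyanov [23]. Our method is different from theirs. We show that inverting two Drinfeld generators in a shifted algebra [15] splits off a quantum torus and changes the shift. This is a trigonometric, integral analogue of the Hamiltonian reduction of shifted Yangians by Kamnitzer, Pham and Weekes [17], and its proof uses conjugation by a root vector in the spirit of Mathieu [20]. We iterate the reduction, keeping track of orbits by the Poisson cores of Brown and Gordon [5]. We do not give a closed formula for $\dim L(\psi)$ in general.

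## 1 Quantum affine algebras at roots of unity

Fix an affine Lie algebra, not of type $A_{2n}^{(2)}$. Let $(a_{ij})_{i,j\in I}$ be the Cartan matrix obtained by deleting the node $0$, and let $d_i$ be the coprime positive integers making $(d_ia_{ij})$ symmetric. Put $q_i=q^{d_i}$. Set $m_i=1$ in the untwisted case and $m_i=d_i$ in the twisted case.

Let $\ell\ge3$ be odd and prime to all the $d_i$, and let $\epsilon$ be a primitive $\ell$th root of unity. Let $A$ be the local ring of $\mathbb C[q]$ at $\epsilon$. Write $\delta(z)=\sum_{k\in\mathbb Z}z^k$ and
$$g_{ij}(z,w)=\frac{q_i^{a_{ij}}z^M-w^M}{z^M-q_i^{a_{ij}}w^M},\qquad M=\max(m_i,m_j).$$

**Definition 1.1** (cf. [15]). Let $\mu=(\mu_i)$ with $\mu_i\in m_i\mathbb Z$. The $\mathbb C(q)$-algebra $U_\mu$ is generated by the coefficients of
$$x_i^\pm(z)=\sum_{k\in\mathbb Z}x^\pm_{i,k}z^{-km_i},$$
$$\psi_i^+(z)=K_i^+z^{\mu_i}\exp\sum_{k>0}h_{i,k}z^{-km_i},\qquad \psi_i^-(z)=K_i^-\exp\sum_{k>0}h_{i,-k}z^{km_i},$$
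and the inverses of the $K_i^\pm$. The $\psi$'s commute, and
$$\psi_i^\star(z)x_j^\pm(w)=g_{ij}(z,w)^{\pm1}x_j^\pm(w)\psi_i^\star(z),\tag1$$
$$[x_i^+(z),x_j^-(w)]=\delta_{ij}\,\delta(z^{m_i}/w^{m_i})\,\frac{\psi_i^+(z)-\psi_i^-(z)}{q_i-q_i^{-1}}.\tag2$$
In (1) we expand about $z=\infty$ if $\star=+$, and about $z=0$ if $\star=-$. Finally, the $x^+$'s among themselves, and the $x^-$'s among themselves, satisfy Drinfeld's quadratic and Serre relations [1], [8], [10].

These last relations generate ideals $\mathcal I^\pm$ in the free algebras $\mathcal F^\pm$ on the $x^\pm_{i,k}$. We need only three properties of them. They are preserved when each $x_j^\pm(z)$ is multiplied by a scalar series in $z^{m_j}$. They are interchanged by reversing products. And they imply, for $j\ne i$,
$$x^+_{i,k+1}x^+_{i,k}=q_i^2x^+_{i,k}x^+_{i,k+1},\qquad \sum_r(-1)^r\begin{bmatrix}1-a_{ij}\\ r\end{bmatrix}_{q_i}(x^+_{i,0})^rx^+_{j,k}(x^+_{i,0})^{1-a_{ij}-r}=0.\tag3$$

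It follows that $U_\mu$ has an anti-automorphism $\mathsf t$ which fixes the $\psi$'s and interchanges $x^+_{i,k}$ and $x^-_{i,k}$. Also, if $f$ is a complex polynomial in $z^{m_i}$ with $f(0)\ne0$, the assignments $x_i^+\mapsto fx_i^+$, $\psi_i^\pm\mapsto f\psi_i^\pm$ define a *shift homomorphism* into $U_\mu$, from the algebra in which $\mu_i$ is increased by $\deg f$.

The torus $H=(\mathbb C^\times)^{2|I|}$ acts on $U_\mu$ by $x_i^\pm\mapsto c_i^\pm x_i^\pm$ and $\psi_i^\pm\mapsto c_i^+c_i^-\psi_i^\pm$. We call its eigenvectors *$H$-homogeneous*. The elements $C_i=K_i^+K_i^-$ are central.

Let $U_{\mu,A}$ be the $A$-subalgebra generated by the elements in 1.1, and put $U_{\mu,\epsilon}=U_{\mu,A}/(q-\epsilon)$. The latter algebra is finitely generated, by (1) and (2). The quantum loop algebra $U_q$, its $A$-form $U_A$ and its specialization $U_\epsilon$ are obtained by taking $\mu=0$ and setting every $C_i=1$. We use the following known facts ([1], [3], [10], [11], [13]).

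(a) $U_q=U^-\otimes U^0\otimes U^+$, where $U^\pm=\mathcal F^\pm/\mathcal I^\pm$ and $U^0$ is the commutative algebra freely generated by the $h_{i,k}$ and the invertible elements $K_i^+$.

(b) $U_A$ is also the $A$-algebra generated by the Chevalley generators, so $U_\epsilon$ is the De Concini–Kac specialization. The extended braid group preserves $U_A$. The braid translates of the Chevalley generators include the $x^\pm_{i,k}$, up to sign, and their $\ell$th powers are central in $U_\epsilon$.

**Proposition 1.2.** *(i) $U_\mu=U^-\otimes U^0_\mu\otimes U^+$, where $U^0_\mu$ is freely generated, as a commutative algebra, by the $h_{i,k}$ and the invertible elements $K_i^\pm$. The same holds over $A$ and at $q=\epsilon$.*

*(ii) An element of $U_\epsilon^\pm$ which is central in $U_\epsilon$ is central in every $U_{\mu,\epsilon}$.*

*Proof.* The algebra $\tilde U_\mu$ defined without the relations $\mathcal I^\pm$ has the usual decomposition $\mathcal F^-\otimes U^0_\mu\otimes\mathcal F^+$. For $S\in\mathcal F^+$, relations (1) and (2) give
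$$[S,x_j^-(z)]=\psi_j^+(z)\,\partial_j^+(z)S-\psi_j^-(z)\,\partial_j^-(z)S.\tag4$$
Here $\partial_j^\pm(z)S$ is a Laurent series in $z^{\mp1}$ with coefficients in $\mathcal F^+$, and it does not depend on $\mu$. In $U_q$ the coefficients of $\psi_j^+$ and $\psi_j^-$ are linearly independent. So, by (a), the operators $\partial_j^\pm$ preserve $\mathcal I^+$. With the mirror statement for $\mathcal I^-$, this proves (i) over $\mathbb C(q)$. Over $A$, the products span and the three factors are flat, so (i) holds over $A$ and at $\epsilon$.

By (4), an element of $U_\epsilon^+$ is central exactly when it commutes with $U^+_\epsilon$ and the $\psi$'s and is killed by all the $\partial_j^\pm$. These conditions do not involve $\mu$. For $U_\epsilon^-$, apply $\mathsf t$. ∎

In particular, the elements $X^\pm_{i,k}=(x^\pm_{i,k})^\ell$ are central in $U_{\mu,\epsilon}$.

If $c\in U_{\mu,A}$ has central image in $U_{\mu,\epsilon}$, then $[c,\,\cdot\,]/(q-\epsilon)$ induces a derivation $D_c$ of $U_{\mu,\epsilon}$. We call such derivations *Hamiltonian*. They include the inner derivations, and $\{c,c'\}=D_c(c')$ is a Poisson bracket on the centre.

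For a rational function $f$ of $Z=z^{m_i}$, define its *norm* by $Nf=\prod_{r=0}^{\ell-1}f(\epsilon^rZ)$. If $f=\sum f_kZ^k$ is a Laurent polynomial, put $x_i(f)=\sum f_kx^+_{i,k}$.

**Lemma 1.3.** *The following hold in $U_{\mu,\epsilon}$.*

*(i) If $f$ is a Laurent polynomial and $Nf=\sum n_kZ^{k\ell}$, then $x_i(f)^\ell=\sum n_kX^+_{i,k}$.*

*(ii) For any $k,l$, the element $X^+_{i,l}$ is a linear combination of iterated Hamiltonian derivatives of $X^+_{i,k}$.*

*Proof.* Apply to (3) the endomorphism of $U^+$ which multiplies $x_i^+(z)$ by $g$. It shows that $x_i(g)$ and $x_i(Zg)$ commute up to $q_i^2$. Hence
$$x_i((1+tZ)g)^\ell=x_i(g)^\ell+t^\ell x_i(Zg)^\ell.$$
Part (i) follows by induction on the number of linear factors of $f$.

By (1), $[h_{i,n},x^+_{i,k}]$ is a multiple of $x^+_{i,k+n}$. The multiple is a unit of $A$ if $\ell\nmid n$. If $\ell\mid n$, it has a simple zero at $\epsilon$, and $h_{i,n}$ is central in $U_{\mu,\epsilon}$. In both cases there is a Hamiltonian derivation $D_n$ with $D_n(x^+_{i,k})=x^+_{i,k+n}$ for all $k$. The series $\exp\sum_{n>0}(-1)^{n-1}t^nD_{\pm n}/n$ takes $x^+_{i,k}$ to $x^+_{i,k}+tx^+_{i,k\pm1}$. So it takes $X^+_{i,k}$ to $X^+_{i,k}+t^\ell X^+_{i,k\pm1}$. This proves (ii). ∎

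## 2 Some localizations of $U_\mu$

Fix $i\in I$, and write $Z=z^{m_i}$, $W=w^{m_i}$. Put $\mu'_j=\mu_j+m_ia_{ij}$ and $U'=U_{\mu'}$, and mark the generators of $U'$ with primes.

Let $\mathcal B$ be obtained from $U'$ by adjoining first a central invertible element $y$, and then an invertible element $b$ such that $ub=q_i^{\deg u}bu$. Here
$$\deg y=2,\qquad \deg\psi_j'^\pm=\deg x_j'^+=a_{ij},\qquad \deg x_j'^-=\deg b=0.$$
Let $\hat{\mathcal B}$ consist of the series whose degrees are bounded below. Both algebras have evident forms over $A$ and at $\epsilon$. We let $H$ fix $y$ and scale $b$ as it scales $x_i^+$.

Put $p_i=(Z-y)^{-1}(Z-q_i^{-2}y)^{-1}$. For $j\ne i$, put $p_j=z^{m_j}-q_j^{-1}y^{m_j}$ if $m_j>m_i$ and $a_{ij}\ne0$, and otherwise
$$p_j=\prod_{r=0}^{-a_{ij}-1}(Z-q_i^{a_{ij}+2r}y).$$
In every case
$$q_i^{a_{ij}}p_j(z;q_i^2y)=g_{ij}(z,w)\,p_j(z;y)\qquad\text{when }W=y.\tag5$$
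Let $p_j^+$ and $p_j^-$ be the expansions about $z=\infty$ and $z=0$. Finally, put
$$\xi=-\frac{q_i}{(q_i-q_i^{-1})^2}\;y^{-2}\,\psi_i'^-\big|_{Z=y}\;b^{-1}.$$
This is a unit of $\hat{\mathcal B}_A$ whose lowest term has degree $-2$.

**Proposition 2.1.** *There is an injective homomorphism $\Delta:U_\mu\to\hat{\mathcal B}$ such that*
$$\Delta\psi_j^\pm=p_j^\pm\psi_j'^\pm,\qquad \Delta x_j^+=p_j^+x_j'^++\delta_{ij}\,b\,\delta(y/Z),\qquad \Delta x_j^-=x_j'^-+\delta_{ij}\,\delta(y/Z)\,\xi.$$
*It is defined over $A$, and it remains injective at $q=\epsilon$.*

These formulas combine Drinfeld's coproduct with the simplest of the difference operator representations of [16].

*Proof.* Relation (1) follows from (5). For (2), partial fractions give
$$p_i^+-p_i^-=\frac{y^{-2}}{1-q_i^{-2}}\Big(\delta(y/Z)-q_i^2\delta(q_i^{-2}y/Z)\Big),$$
and therefore
$$[\,b\,\delta(y/Z),\ \delta(y/W)\xi\,]=\delta(Z/W)\frac{(p_i^+-p_i^-)\psi_i'^-}{q_i-q_i^{-1}}.$$
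Next, $p_j^+x_j'^+(z)$ commutes with $\delta(y/W)\xi$, by (1), (5) and the identity $g_{ij}(z,w)g_{ij}(w,z)=1$. Adding the contribution of $[p_j^+x_j'^+,x_k'^-]$ gives (2). So $\Delta$ is defined on $\tilde U_\mu$.

Suppose that $\Delta$ does not kill $\mathcal I^+$. Choose a weight vector $S\in\mathcal I^+$ of least height with $\Delta S\ne0$. By (4), $\Delta S$ commutes with $\Delta x_i^-(z)$. Write $\Delta S=\sum_{n\ge0}b^nS_n$, where the $S_n$ do not involve $b$. Then $S_0=0$, since it is the image of $S$ under $x_j^+\mapsto p_j^+x_j'^+$. Take the least $n$ with $S_n\ne0$. The $b^{n-1}$-component of the commutator shows that $b^nS_n$ commutes with every $y^k\xi$, and so with $y$. This is impossible, because $yb^n=q_i^{2n}b^ny$. The same argument, with $by^k$ in place of $y^k\xi$, shows that $\Delta$ kills $\mathcal I^-$.

For injectivity, filter $U^-\otimes U^0_\mu\otimes U^+$ by the total number of $x$'s, and do the same for $U'$. The top part of $\Delta u$ is obtained from the top part of $u$ by the substitutions $x^-\mapsto x'^-$, $\psi^\pm\mapsto p^\pm\psi'^\pm$ and $x^+\mapsto p^+x'^+$. The second becomes invertible once $y^{\pm1}$ is adjoined. The third is an isomorphism modulo $y$. So $\Delta u\ne0$ if $u\ne0$. This argument also applies at $\epsilon$. ∎

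Put $E=x^+_{i,0}$ and $E'=x^+_{i,-1}$.

**Proposition 2.2.** *The elements $E,E'$ generate an Ore set in $U_{\mu,A}$, and there is an $H$-equivariant isomorphism*
$$\varphi:U_{\mu,A}[E^{-1},E'^{-1}]\longrightarrow\mathcal B_A$$
*such that $\varphi(u)$ and $\Delta(u)$ have the same lowest term for every $u$. Moreover,*
$$\varphi(E)=b,\qquad\varphi(E')=by^{-1},\qquad\varphi(x^-_{j,k})=x'^-_{j,k}\quad(j\ne i),$$
*and $U_{\mu,\epsilon}$ embeds in $\mathcal B_\epsilon$.*

*Proof.* Identify $U_\mu$ with its image under $\Delta$. We have
$$x^+_{i,k}=by^k+(\text{terms of degree}\ge2).\tag6$$
So $E$ and $E'$ are units of $\hat{\mathcal B}_A$. Let $\mathcal R$ be the $A$-subalgebra generated by $U_{\mu,A}$, $E^{-1}$ and $E'^{-1}$.

Put $\mathcal C_n=\{u\in\hat{\mathcal B}:uE=q_i^nEu\}$ and $\mathcal C=\bigoplus_n\mathcal C_n$. Conjugation by $E$ preserves the filtration of $\hat{\mathcal B}$ and acts by distinct scalars on its graded pieces. Hence a nonzero element of $\mathcal C_n$ has lowest term of degree $n$, and every $u\in\hat{\mathcal B}$ is uniquely a convergent sum of elements $u_n\in\mathcal C_n$. This has two consequences. Taking lowest terms on each $\mathcal C_n$ defines an injective homomorphism $\varphi:\mathcal C\to\mathcal B$. Also, if $[u,E]\in\mathcal C$, then $u\in\mathcal C$.

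*Step 1: $\mathcal R\subset\mathcal C$.* By (1) and (3), $\mathcal C$ contains the $K_j^\pm$, the $x^+_{j,k}$ with $j\ne i$, and $x^+_{i,0}$, $x^+_{i,\pm1}$. It contains $h_{i,\pm1}$, since it contains their commutators with $E$. So it contains all the $x^+_{i,k}$. Taking commutators with $E$ again, we see that it contains all the $h_{j,k}$, and then all the $x^-_{j,k}$. Finally, $E^{-1}\in\mathcal C_0$ and $E'^{-1}\in\mathcal C_2$.

*Step 2: $\mathcal R=\bigoplus_n(\mathcal R\cap\mathcal C_n)$.* Since $E^\ell$ is central modulo $q-\epsilon$, the operator $u\mapsto(E^{-\ell}uE^\ell-u)/(q-\epsilon)$ preserves $\mathcal R$. Its eigenvalue on $\mathcal C_n$ is $(q_i^{n\ell}-1)/(q-\epsilon)$, which equals $nd_i\ell/\epsilon$ at $q=\epsilon$. The differences of these eigenvalues are therefore units of $A$. This proves the claim, and shows that $\varphi(\mathcal R)\subset\mathcal B_A$.

*Step 3: $\mathcal R$ is dense in $\hat{\mathcal B}_A$.* For $k\ge0$, the element $x^+_{i,-k}$ has the same lowest term as the unit $E(E^{-1}E')^k$. So it is invertible in the closure of $\mathcal R$. By (6), as $k\to\infty$,
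$$(x^+_{i,-k-1})^{-1}x^+_{i,-k}\to y,\qquad x^+_{i,-k}\,y^k\to b.$$
Thus the closure contains $y^{\pm1}$ and $b^{\pm1}$. The formulas in 2.1 can now be solved in turn for $\psi'^\pm$, $x'^+$ and $x'^-$.

Steps 2 and 3 give $\varphi(\mathcal R)=\mathcal B_A$. The stated values of $\varphi$ are clear from 2.1. Conjugation by $b$ and by $by^{-1}$ is diagonalizable on $\mathcal B$, with powers of $q_i$ as eigenvalues. So each $u\in U_{\mu,A}$ is killed by a product of operators $u\mapsto uE-q_i^nEu$, and similarly for $E'$. As $E$ and $E'$ commute up to a power of $q$, this gives the Ore conditions. The last assertion follows from the injectivity of $\Delta$ at $\epsilon$. ∎

Thus $\mathcal B_\epsilon$ is the localization of $U_{\mu,\epsilon}$ at the central element $X^+_{i,0}X^+_{i,-1}$.

From now on, "irreducible" means finite-dimensional and irreducible. Let $V'$ be an irreducible $U'_\epsilon$-module, and let $\eta,\beta\in\mathbb C^\times$. Let $y$ and $b^\ell$ act on $V'$ by $\eta$ and $\beta$, and induce to $\mathcal B_\epsilon$. Through $\varphi$, we obtain a $U_{\mu,\epsilon}$-module
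$$\operatorname{Ind}_i(V';\eta,\beta)=\bigoplus_{r=0}^{\ell-1}b^rV'.$$

**Corollary 2.3.** *These modules are exactly the irreducible $U_{\mu,\epsilon}$-modules on which $X^+_{i,0}X^+_{i,-1}\ne0$.*

*Proof.* On an irreducible $\mathcal B_\epsilon$-module, the central elements $y^\ell$ and $b^\ell$ act as scalars. So $y$ has $\ell$ eigenspaces, which are permuted cyclically by $b$ and preserved by $U'_\epsilon$. A module of this form is irreducible if and only if one eigenspace is irreducible under $U'_\epsilon$. ∎

## 3 Finite-dimensional representations

Let $\rho$ be an irreducible representation of $U_{\mu,\epsilon}$, and let $D$ be a Hamiltonian derivation. On a finite set of generators, the equation $\dot\rho_t=\rho_t\circ D$ is a polynomial differential equation for matrices. So it has a holomorphic solution for small $t$, namely
$$\rho_t=\sum_{n\ge0}\frac{t^n}{n!}\,\rho\circ D^n,\tag7$$
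and this is again an irreducible representation. We call such a family a *flow*. Two irreducible representations are *conjugate* if they are joined by a finite chain of flows, isomorphisms and twists by elements of $H$.

Write $\chi_V$ for the central character of $V$. The *Poisson rank* of $V$ is the rank of the form $(c,c')\mapsto\chi_V(\{c,c'\})$ on the centre.

Let $\psi=(\psi_i)$, where $\psi_i\in\mathbb C(z^{m_i})$ is regular and nonzero at $0$. Put $\nu_i=\deg\psi_i$, the order of the pole at $\infty$. The Verma module of $U_{\nu,\epsilon}$ with highest weight $\psi$ is generated by a vector $v$ which is killed by the $x^+_{i,k}$, and on which $\psi_i^\pm(z)$ act by the two expansions of $\psi_i$. Let $L(\psi)$ be its quotient by the largest submodule contained in the sum of the lower weight spaces. The vectors of $L(\psi)$ killed by all the $x^+_{i,k}$ are the multiples of $v$. So, if $L(\psi)$ is finite-dimensional, it is irreducible and determines $\psi$.

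Let $\Pi_\mu$ be the set of such $\psi$ for which $\psi_j(0)=1$ and $N\psi_j$ is a polynomial for all $j$, and
$$\deg\psi_j=\mu_j+\sum_{i\in I}n_im_ia_{ij}\qquad(j\in I)$$
for some integers $n_i\ge0$. The $n_i$ are unique. Put $d(\psi)=\sum n_i$.

Fix a total order on $I$. Let $i_1\le\dots\le i_d$ be the sequence in which each $i$ occurs $n_i$ times. A *standard module of type $\psi$* is a module
$$\operatorname{Ind}_{i_1}\cdots\operatorname{Ind}_{i_d}L(\psi),$$
for any values of the $2d$ parameters. We can now state our main result.

**Theorem 3.1.** *(i) For $\psi\in\Pi_\mu$, the standard modules of type $\psi$ are irreducible $U_{\mu,\epsilon}$-modules and lie in a single conjugacy class $\mathcal O(\psi)$. Every irreducible $U_{\mu,\epsilon}$-module lies in $\mathcal O(\psi)$ for exactly one $\psi\in\Pi_\mu$.*

*(ii) Every $V\in\mathcal O(\psi)$ has Poisson rank $2d(\psi)$, and*
$$\dim V=\ell^{\,d(\psi)}\dim L(\psi).$$

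*(iii) Two members of $\mathcal O(\psi)$ are isomorphic if and only if they have the same central character.*

The proof is given in Sections 4 and 5. We first draw the consequences for the quantum loop algebra. By a *sign automorphism* of $U_\epsilon$ we mean one which multiplies $x_i^+$ and $\psi_i^\pm$ by a sign depending on $i$, and fixes the $x_i^-$.

**Corollary 3.2.** *The irreducible representations of $U_\epsilon$, up to flows and sign automorphisms, are parametrized by $\Pi_0$, and 3.1(ii) and (iii) hold for them. In particular, the dimension of an irreducible representation of Poisson rank $2d$ is divisible by $\ell^d$.*

*Proof.* Each $H$-homogeneous piece of $U_{0,\epsilon}$ maps isomorphically to its image in $U_\epsilon$, because the $C_i$ are homogeneous central units. So central elements and Hamiltonian derivations of $U_\epsilon$ lift to $U_{0,\epsilon}$.

Every $H$-orbit of irreducible $U_{0,\epsilon}$-modules contains one on which all $C_i=1$. Flows preserve the values of the $C_i$, and $H$ carries flows to flows. The stabilizer of the conditions $C_i=1$ in $H$ is generated by the sign automorphisms and the subtorus $c_i^+c_i^-=1$. That subtorus acts by the flows of the $(K_j^+)^\ell$. Now apply 3.1. ∎

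**Corollary 3.3.** *Suppose that the algebra is untwisted, with dual Coxeter number $h^\vee$. Every irreducible representation of $U_\epsilon$ with $d\ne0$ has dimension divisible by $\ell^{h^\vee-1}$, and this dimension is attained.*

*Proof.* For $\psi\in\Pi_0$, the degrees of the $\psi_i$ form a dominant element of the coroot lattice, of height $d(\psi)$. The least nonzero such height is $h^\vee-1$. If all the $\psi_i$ are polynomials, then $L(\psi)$ is one-dimensional. ∎

*Remark.* For $\mu=0$ and $d=0$, each $N\psi_i$ is constant. Then $\psi_i$ is a multiple of $P_i(\epsilon^{-2d_i}Z^{-1})/P_i(Z^{-1})$ for a polynomial $P_i$, as in [8]. In type $A$, Corollary 3.3 gives the dimension of the minimal cyclic representations of [12].

The proof of 3.1 uses an algebraic substitute for conjugacy, adapted from [5]. Call a two-sided ideal *stable* if it is preserved by $H$ and by all Hamiltonian derivations. The *core* $\mathcal P(V)$ of an irreducible module $V$ is the largest stable ideal which annihilates $V$. An $H$-homogeneous element lies in $\mathcal P(V)$ exactly when it and all its iterated Hamiltonian derivatives annihilate $V$.

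**Lemma 3.4.** *(i) Conjugate modules have the same core. Modules with the same core have the same Poisson rank.*

*(ii) If an $H$-homogeneous central element $c$ is not in $\mathcal P(V)$, then a composite of arbitrarily short flows takes $V$ to a module on which $c\ne0$.*

*Proof.* By (7), the set of $t$ for which a given stable ideal is killed by $\rho_t$ is open and closed. So cores are constant along flows, and clearly along $H$-orbits. For each $r$, the $r\times r$ minors of all the matrices $(\{c_a,c_b\})$ generate an ideal of the centre. This ideal is preserved by $H$, and by Hamiltonian derivations because of the Jacobi identity. Hence these minors vanish on $V$ exactly when they lie in $\mathcal P(V)$. This proves (i).

For (ii), note that the iterated derivatives of $c$ occur as Taylor coefficients of $c$ along composites of flows. ∎

## 4 The restricted case

Call $V$ *restricted* if $\mathcal P(V)$ contains all the $X^\pm_{i,k}$. In this section we classify the restricted modules.

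We need the real root vectors. Let $\Gamma$ be the set of real affine roots $\alpha+k\boldsymbol\delta$, where $\alpha$ is a positive finite root, $k\ge0$, and $\boldsymbol\delta$ is the null root. Call the height of $\alpha$ the height of such a root. The corresponding root vectors $e_\gamma$ span a Lie algebra $\mathfrak n$, which is generated by those of height one. The following facts are known ([2], [3], [4], [9], [18]).

(c) An infinite reduced word orders $\Gamma$ and defines braid translates $E_\gamma$ of the Chevalley generators, with $E_{\alpha_i+km_i\boldsymbol\delta}=\pm x^+_{i,k}$. The ordered monomials $E^{\mathbf c}$ are linearly independent in $U_\epsilon$. They span an $A$-algebra, as do those supported on any initial segment of $\Gamma$. The ordered products $E^{(\mathbf c)}$ of divided powers also span an $A$-algebra, whose limit at $q=1$ is $U(\mathfrak n)$.

(d) The quantum Frobenius map ([19], 35.1 and 41.1; [21]) is a homomorphism from the last algebra to $U(\mathfrak n)$, sending $q$ to $\epsilon$. It sends $E^{(\mathbf c)}$ to $\pm e^{(\mathbf c/\ell)}$ if $\ell$ divides $\mathbf c$, and to $0$ otherwise.

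Comparison with the limit $q=1$ shows that, over $\mathbb C(q)$, the algebra in (c) is generated by the $x^+_{i,k}$ with $k\ge0$. Hence $E_\gamma\in U^+\cap U_A=U_A^+$. By 1.2(ii), $E_\gamma^\ell$ is central in $U_{\mu,\epsilon}$.

**Proposition 4.1.** *If $\mathcal P(V)$ contains all the $X^+_{i,k}$, then the $x^+_{i,k}$ generate a nilpotent algebra of operators on $V$.*

*Proof.* We show by induction on height that $E_\gamma^\ell\in\mathcal P(V)$. The case of height one is the hypothesis. Otherwise, choose $\gamma',\gamma''\in\Gamma$ such that $[e_{\gamma'},e_{\gamma''}]$ is a nonzero multiple of $e_\gamma$. Write
$$[E_{\gamma'}^{(\ell)},E_{\gamma''}^{(\ell)}]=\sum_{\mathbf c}r_{\mathbf c}E^{(\mathbf c)},\qquad r_{\mathbf c}\in A.$$
By (d), the coefficient of $E_\gamma^{(\ell)}$ is a unit.

The $q$-factorial of $\ell$ has a simple zero at $\epsilon$. So, up to a nonzero scalar, $\{E_{\gamma'}^\ell,E_{\gamma''}^\ell\}$ is the reduction of $(q-\epsilon)\sum r_{\mathbf c}E^{(\mathbf c)}$. By (c), the coefficients of this sum in the basis $E^{\mathbf c}$ lie in $A$. The monomials with all exponents less than $\ell$ disappear at $q=\epsilon$, and $E_\gamma^\ell$ has a nonzero coefficient. Every other surviving monomial is divisible by $E_\zeta^\ell$ for some $\zeta$ of smaller height than $\gamma$. Since the bracket lies in $\mathcal P(V)$, so does $E_\gamma^\ell$.

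By (1), the $f$ for which $x_i(f)$ kills $V$ form an ideal of $\mathbb C[Z^{\pm1}]$, and this ideal is nonzero. So finitely many $x^+_{i,k}$ with $k\ge0$ span the same space of operators on $V$ as all of them. They lie in the subalgebra attached to an initial segment of $\Gamma$. Modulo the $E_\gamma^\ell$, this subalgebra is finite-dimensional and positively graded, so its augmentation ideal is nilpotent. ∎

**Proposition 4.2.** *If all the $N\psi_i$ are polynomials, then $L(\psi)$ is finite-dimensional, and its annihilator is preserved by all Hamiltonian derivations.*

*Proof.* Each pole of $\psi_i$ can be paired with a zero which differs from it by an $\ell$th root of unity. So $\psi_i$ is the value at $q=\epsilon$ of
$$f_i(Z)\,q_i^{\deg P_i}\frac{P_i(q_i^{-2}Z^{-1})}{P_i(Z^{-1})},$$
for complex polynomials $f_i,P_i$ with $f_i(0)\ne0$ and $P_i(0)=1$.

By the theorems of Chari and Pressley [6], [8], the irreducible highest weight $U_q$-module with Drinfeld polynomials $P_i$ is finite-dimensional. (To apply them, embed $\mathbb C(q)$ in $\mathbb C$.) Let $v$ be its highest weight vector, and put $M=U_Av$. The contravariant form defined by $\mathsf t$ is nondegenerate and takes values in $A$ on $M$. So $M$ is a free $A$-module of finite rank.

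Let $U_{\nu,A}$ act on $M$ through the shift homomorphisms given by the $f_i$, and let $\mathcal K$ be the annihilator. Then $U_{\nu,A}/\mathcal K$ is free of finite rank. Hence the image of $\mathcal K$ in $U_{\nu,\epsilon}$ has finite codimension and is preserved by Hamiltonian derivations. It annihilates $L(\psi)$, which is a subquotient of $M/(q-\epsilon)M$. To finish, recall that a derivation of a finite-dimensional complex algebra preserves every maximal ideal. ∎

**Proposition 4.3.** *The restricted $U_{\mu,\epsilon}$-modules are the $L(\psi)$ such that $\deg\psi_i=\mu_i$ and $N\psi_i$ is a polynomial for all $i$. They have Poisson rank $0$. Two of them have the same core if and only if their highest weights differ by constants $c_i$. In that case they are twists of each other by $H$, and their central characters agree only if all $c_i=1$.*

*Proof.* For $\psi$ as stated, the central elements $X^\pm_{i,k}$ have nonzero weight, so they kill $L(\psi)$. By 4.2, they lie in its core. Also by 4.2, $\{c,c'\}=D_c(c'-\chi(c'))$ kills $L(\psi)$, where $\chi$ is the central character. So the Poisson rank is $0$.

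Conversely, let $V$ be restricted. By 4.1 and its mirror image, both the $x^+$'s and the $x^-$'s act nilpotently. So $V$ is generated by a highest weight vector $v$, and $v\notin\sum x^-_{i,k}V$. The vectors $x^-_{i,k}v$ are linearly dependent. By (2), the eigenvalues of $\psi_i^\pm(z)$ on $v$ are therefore expansions of one rational function $\psi_i$. It follows that $V\cong L(\psi)$.

We must show that $N\psi_i$ is a polynomial. For a rational function $\phi$ of $Z$, regular and nonzero at $0$, define a linear form $\Lambda_\phi$ on $\mathbb C[Z^{\pm\ell}]$ as follows. Its value on $Z^{k\ell}$ is the eigenvalue of $\{X^-_{i,0},X^+_{i,k}\}$ on a highest weight vector whose $i$th weight is $\phi$. This is computed from (1) and (2) at the node $i$ alone. Since $V$ is restricted, $\Lambda_{\psi_i}=0$. The shift homomorphisms and 1.3(i) give
$$\Lambda_{f\phi}(g)=\Lambda_\phi(Nf\cdot g)\tag8$$
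for polynomials $f$ with $f(0)\ne0$. Clearly $\Lambda_1=0$.

We claim that $\Lambda_{1/(Z-a)}\ne0$ for $a\in\mathbb C^\times$. Relations (1) and (2) at the node $i$ hold on the free $A$-module with basis $v_0,v_1,\dots$ if we set
$$x_i^-(z)v_n=\delta(aq_i^{-2n}/Z)\,v_{n+1},\qquad x_i^+(z)v_n=\frac{1-q_i^{2n}}{a(1-q_i^2)(q_i-q_i^{-1})}\,\delta(aq_i^{2-2n}/Z)\,v_{n-1},$$
and let $\psi_i^\pm(z)$ act on $v_n$ by the expansions of
$$\frac{q_i^{-2n}(Z-aq_i^2)}{(Z-aq_i^{2-2n})(Z-aq_i^{-2n})}.$$
The highest weight is $1/(Z-a)$. The eigenvalue of $(x^+_{i,0})^\ell(x^-_{i,0})^\ell$ on $v_0$ is a unit times $\prod_{n=1}^\ell(1-q_i^{2n})$. It has a simple zero at $\epsilon$, which proves the claim.

Now write $\psi_i=R/P$ with $P(0)R(0)\ne0$. By (8), the annihilator of $\Lambda_{1/P}$ in $\mathbb C[Z^{\pm\ell}]$ contains $NP$. By the claim, it does not contain $N(P/(Z-a))$ for any root $a$ of $P$. So it is generated by $NP$. It also contains $NR$, because $\Lambda_{\psi_i}=0$. Hence $NP$ divides $NR$, as required.

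Twisting by $H$ multiplies the $\psi_i$ by arbitrary constants. These constants are detected by the central elements $C_i$ and $(K_i^+)^\ell$, since $\ell$ is odd.

It remains to suppose that $L(\psi)$ and $L(\psi')$ have the same core. Rescale $\psi'$ so that each $C_i$ acts on both modules by the same scalar $\zeta_i$. Let $u$ kill $L(c\psi)$ for all $c\in\{\pm1\}^I$. We show that $u$ kills $L(\psi')$. We may assume that $u$ has a definite weight and is an eigenvector for the sign automorphisms. Multiply its $H$-homogeneous components by suitable monomials in the $C_i/\zeta_i$. This gives an $H$-homogeneous element which acts as $u$ does on $L(\psi)$ and on $L(\psi')$. By 4.2 it lies in the common core, so $u$ kills $L(\psi')$. Therefore $L(\psi')\cong L(c\psi)$ for some $c\in\{\pm1\}^I$. ∎

## 5 The general case

We keep the notation of Section 2, and regard $U_{\mu,\epsilon}$ as a subalgebra of $\mathcal B_\epsilon$ through $\varphi$. Hamiltonian derivations, flows and stable ideals are defined for $\mathcal B_\epsilon$ as before.

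An element $c\in\mathcal B_A$ with central image can be written as $c_0S^{-1}$. Here $S$ is a power of $(EE')^\ell$, and $c_0\in U_{\mu,A}$ has central image. Then
$$D_c=S^{-1}(D_{c_0}-cD_S).\tag9$$
So the extension and the contraction of a stable ideal are stable.

The centre of $\mathcal B_\epsilon$ is spanned by the elements $c'y^kb^{r\ell}$, where $c'$ is central in $U'_\epsilon$, homogeneous for $\deg$, and $\deg c'+2k\equiv0\pmod\ell$. For every such $c'$ a suitable $k$ exists, because $\ell$ is odd. The corresponding derivations are as follows.

- $D_{y^\ell}$ is a central unit times the derivation which counts powers of $b$.
- $D_{b^\ell}$ is a central unit times the derivation given by $\deg$.
- $D_{c'y^k}$ kills $y$, acts on $U'_\epsilon$ as $y^kD_{c'}$, and multiplies $b$ by a central element.

**Lemma 5.1.** *If $V=\operatorname{Ind}_i(V';\eta,\beta)$, then*
$$\mathcal P(V)\mathcal B_\epsilon=\mathcal P(V')\mathcal B_\epsilon,\qquad \mathcal P(V)=U_{\mu,\epsilon}\cap\mathcal P(V')\mathcal B_\epsilon.$$
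*Thus $\mathcal P(V)$ and $\mathcal P(V')$ determine each other. The Poisson rank of $V$ exceeds that of $V'$ by $2$.*

*Proof.* A stable ideal of $\mathcal B_\epsilon$ is graded by powers of $b$, by $\deg$ and by $H$. On $U'$, the grading by $\deg$ comes from $H$. So the ideal is also graded by powers of $y$, and it equals $\mathcal Q\mathcal B_\epsilon$ for an $H$-stable ideal $\mathcal Q$ of $U'_\epsilon$. By the list above, $\mathcal Q\mathcal B_\epsilon$ is stable exactly when $\mathcal Q$ is stable. It kills $V$ exactly when $\mathcal Q$ kills $V'$. This gives the two formulas.

Localization does not change the Poisson rank. The bracket of $y^\ell$ and $b^\ell$ is a unit. The elements $c'y^k$ Poisson-commute with $y^\ell$, and their mutual brackets are those of the $c'$ multiplied by powers of $y$. So the rank increases by $2$. ∎

Let $J(V)$ be the set of $j\in I$ such that $X^+_{j,0}\notin\mathcal P(V)$. By 1.3(ii), the mode $0$ can be replaced here by any other.

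**Lemma 5.2.** *(i) If $i\in J(V)$, a composite of arbitrarily short flows takes $V$ to a module $\operatorname{Ind}_i(V';\eta,\beta)$.*

*(ii) The set $J(V)$ is unchanged if $X^+$ is replaced by $X^-$ in its definition. In particular, $V$ is restricted exactly when $J(V)$ is empty.*

*(iii) $J(\operatorname{Ind}_i(V';\eta,\beta))=J(V')\cup\{i\}$.*

*Proof.* Use 3.4(ii) to make $X^+_{i,0}$ nonzero. Use it again, with flows short enough to preserve this, to make $X^+_{i,-1}$ nonzero. Then (i) follows from 2.3.

For (ii), let $i\in J(V)$. By (i), we may assume that $V$ is induced. The lowest term of $\varphi(x^-_{i,0})$ is that of $\xi$, which is a unit. So the lowest term of $\varphi(X^-_{i,0})$ is a unit. The ideal $\mathcal P(V')\mathcal B_\epsilon$ is graded and proper, so $X^-_{i,0}\notin\mathcal P(V)$. The converse follows by applying this to the dual of $V$, made into a module by $\mathsf t$, whose core is $\mathsf t(\mathcal P(V))$.

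For $j\ne i$, we have $\varphi(X^-_{j,0})=X'^-_{j,0}$. So (iii) follows from (ii) and 5.1. ∎

**Lemma 5.3.** *If $V_1'$ and $V_2'$ are conjugate, then so are $\operatorname{Ind}_i(V_1';\eta_1,\beta_1)$ and $\operatorname{Ind}_i(V_2';\eta_2,\beta_2)$.*

*Proof.* Along the flow of $D_c$ for $\mathcal B_\epsilon$, the value of $c$ is a constant $\gamma$. By (9), this flow is locally a reparametrization of the flow of $D_{c_0-\gamma S}$ for $U_{\mu,\epsilon}$. So we may use flows for $\mathcal B_\epsilon$.

The flow of $D_{y^\ell}$ changes $\beta$ arbitrarily and nothing else. Combined with the action of $H$, it twists $V'$ by any element of $H$. The flow of $D_{b^\ell}$ changes $\eta$ arbitrarily, and twists $V'$ by an element of $H$.

Finally, let $D_{c'}$ be a Hamiltonian derivation of $U'_\epsilon$. Write $c'=\sum c'_n$ with $\deg c'_n=n$, and put $c=\sum c'_n(y/\eta)^{k_n}$, where $n+2k_n\equiv0\pmod\ell$. The flow of $D_c$ fixes $y$. On the $\eta$-eigenspace of $y$, it moves $V'$ by the flow of $D_{c'}$. ∎

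*Proof of Theorem 3.1.* Let $\psi\in\Pi_\mu$. The standard modules of type $\psi$ are irreducible of dimension $\ell^{d(\psi)}\dim L(\psi)$, by 4.2 and 2.3. They are mutually conjugate, by 5.3. They have Poisson rank $2d(\psi)$, by 4.3 and 5.1. Dimension and Poisson rank are invariant under conjugacy, so (ii) follows. Moreover, 5.2 shows that every $V\in\mathcal O(\psi)$ satisfies
$$J(V)=\{j\in I:n_j>0\}.\tag{10}$$

We show by induction on $\dim V$, for all $\mu$ at once, that every irreducible $V$ lies in some $\mathcal O(\psi)$. If $J(V)$ is empty, this follows from 5.2(ii) and 4.3. Otherwise, let $i$ be the least element of $J(V)$. By 5.2(i), $V$ is conjugate to some $\operatorname{Ind}_i(V';\eta,\beta)$. By induction, $V'$ is conjugate to a standard module of type $\psi\in\Pi_{\mu'}$. By 5.2(iii) and (10), no index smaller than $i$ occurs in that standard module. Applying $\operatorname{Ind}_i$ to it therefore gives a standard module of type $\psi\in\Pi_\mu$. By 5.3, this is conjugate to $V$.

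Next, we show by induction on $d$ that the core of a standard module determines its type. If $d=0$, use 4.3. Otherwise, by (10), the core determines the least index $i_1$. By 5.1, it then determines the core of the standard $U_{\mu',\epsilon}$-module from which the given one is induced, and induction applies. Since conjugate modules have the same core, this completes the proof of (i).

We prove (iii) by induction on $d(\psi)$. The case $d=0$ is contained in 4.3. Let $V_1,V_2\in\mathcal O(\psi)$ have the same central character, and put $i=i_1$. Hamiltonian derivations preserve the centre. So, by (7), the central characters remain equal when the same short flows are applied to both modules. Flows can be reversed and respect isomorphism. By 5.2(i), we may therefore assume that
$$V_s=\operatorname{Ind}_i(V_s';\eta_s,\beta_s),\qquad s=1,2.$$
The centre of $\mathcal B_\epsilon$ is a localization of the centre of $U_{\mu,\epsilon}$, so it acts on $V_1$ and $V_2$ by the same character. In particular, $\beta_1=\beta_2$ and $\eta_1^\ell=\eta_2^\ell$. Choosing the appropriate eigenspace of $y$, we may take $\eta_1=\eta_2$. The elements $c'y^k$ now show that $V_1'$ and $V_2'$ have the same central character. They have the same core by 5.1, so they both have type $\psi$. By induction they are isomorphic, and hence $V_1\cong V_2$. ∎
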